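\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\newcommand{\co}{\colon\thinspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ev}{\mathrm{ev}}

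\begin{document}

\title{Closed hyperbolic $3$-manifolds are virtually cubed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed hyperbolic $3$-manifold has a finite cover that is homeomorphic to a non-positively curved cube complex. The vertex links can be taken to be flag-no-square, so the cover is assembled from combinatorial copies of compact right-angled hyperbolic polyhedra, four around each edge.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a closed $3$-manifold. A \emph{cubing} of $M$ is a homeomorphism from $M$ to a cube complex. It is \emph{non-positively curved} if the link of every vertex is a flag triangulation of the $2$-sphere. A flag complex is \emph{flag-no-square} if in addition every cycle of four edges has a diagonal. By theorems of Pogorelov and Andreev \cite{Andreev}, the flag-no-square triangulations of the sphere are precisely the duals of the compact right-angled polyhedra in $\Hy^3$.

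Our main result is that such cubings exist in every commensurability class.

\begin{thm}\label{main}
Every closed hyperbolic $3$-manifold has a finite cover that admits a non-positively curved cubing in which all vertex links are flag-no-square.
\end{thm}

Non-positively curved cubings were introduced by Gromov \cite{Gromov}, and Aitchison and Rubinstein \cite{AR} developed them as a tool for studying $3$-manifolds. It was once thought that every hyperbolic $3$-manifold might have one. Li \cite{Li} disproved this: if a one-cusped manifold contains no closed essential surface, then only finitely many of its Dehn fillings have such a cubing. So the passage to a cover in Theorem \ref{main} is necessary.

Bergeron and Wise \cite{BW}, using the surfaces of Kahn and Markovic \cite{KM1}, showed that a closed hyperbolic $3$-manifold is \emph{homotopy equivalent} to a compact non-positively curved cube complex. Agol \cite{Agol}, building on work of Wise \cite{Wise}, proved that this complex is virtually special in the sense of \cite{HW}. These arguments do not control the dimension of the complex, and they leave open whether a finite cover of $M$ is itself a non-positively curved cube complex. (For the surrounding circle of problems see \cite{AgolICM, WiseICM}.)

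For one class of manifolds the cube complex has long been visible inside the manifold. Chesebro, DeBlois and Wilton \cite{CDW} showed that the square complex dual to a decomposition into right-angled ideal polyhedra is virtually special, and that a manifold with such a decomposition need not be commensurable with a reflection orbifold. Theorem \ref{main} says that the closed, combinatorial counterpart of their hypothesis always holds virtually.

\begin{cor}\label{consequences}
Every closed hyperbolic $3$-manifold has a finite cover $M'$ with the following properties.
\begin{enumerate}
\item $M'$ is obtained from finitely many compact right-angled polyhedra by gluing faces with combinatorial isomorphisms, so that four polyhedra surround each edge and eight surround each vertex.
\item $M'$ is homeomorphic to a special cube complex that carries a piecewise hyperbolic, locally $\mathrm{CAT}(-1)$ metric.
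\item $\pi_1M'$ acts freely and cocompactly on a $\mathrm{CAT}(0)$ cube complex homeomorphic to $\R^3$.
\end{enumerate}
\end{cor}

The gluings in (1) cannot in general be isometries. If they were, the faces would form an immersed totally geodesic surface, and there are closed hyperbolic $3$-manifolds that contain none \cite[\S 5.3]{MaR}.

Mostow rigidity prevents us from transporting the dodecahedral tiling of $\Hy^3$ to a cover of $M$ by a small distortion. The first ingredient in our proof is that this obstruction disappears for manifolds with boundary.

\begin{thm}\label{embedding}
Let $N$ be a compact, connected, orientable hyperbolic $3$-manifold whose boundary is non-empty, smooth and strictly convex, and consists of incompressible surfaces of genus at least two. Suppose that the holonomy group of $N$ lies in some cocompact lattice. Then for every cocompact lattice $\Lambda<\mathrm{PSL}_2(\C)$ and every $\epsilon>0$, some finite cover of $N$ has a hyperbolic metric that is $\epsilon$-close in the $C^2$ norm to the lifted metric and has holonomy in $\Lambda$.
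\end{thm}

The closest precedents are Bowen's theorem on free subgroups of lattices \cite{Bowen}, and the surface subgroup theorem and the proof of the Ehrenpreis conjecture by Kahn and Markovic \cite{KM1, KM2}. We use Bowen's passage from invariant measures to finite covers, and we glue covers by means of the malnormal special quotient theorem, as in \cite{Agol}. The flexibility that makes the gluing possible comes from theorems of Linton \cite{Linton} and Jaikin-Zapirain \cite{JZ1, JZ2}.

We apply Theorem \ref{embedding} twice. The first application places a cover of a fixed manifold $Z$, built by the reflection trick, inside a finite cover of $M$. The second tiles a cover of the complement by dodecahedra. The walls of this tiling reach the boundary in a pattern about which we know only that it has bounded complexity. The manifold $Z$ is designed in advance so that every such pattern can be continued across it. Our argument gives no bound on the degree of the cover, and it does not treat cusped manifolds.

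In Section \ref{sec:prelim} we describe cubings in terms of their walls. Section \ref{sec:graph} constructs the graph from which $Z$ is built, and in Section \ref{sec:cubing} we deduce Theorem \ref{main} and Corollary \ref{consequences} from Theorem \ref{embedding}. Sections \ref{sec:deform} and \ref{sec:lattices} prove Theorem \ref{embedding} and may be read independently of the rest.

%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%

\subsection{Cube complexes and wall systems}

A \emph{curve system} in a closed surface is an immersed closed $1$-manifold whose only singularities are transverse double points, called \emph{crossings}.

\begin{dfn}
A \emph{wall system} in a compact $3$-manifold $Y$ is a closed subset $\Sigma$ that is locally PL equivalent to a union of coordinate planes in $\R^3$ or, along $\partial Y$, to a union of vertical coordinate planes in the upper half-space. Its \emph{boundary} is the curve system $\Sigma\cap\partial Y$. The compact manifolds obtained by cutting $Y$ along $\Sigma$ are the \emph{cells}. The double curves of $\Sigma$ divide the part of the boundary of a cell that comes from $\Sigma$ into \emph{faces}.

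A cell is \emph{tidy} if it is a ball, its faces are disks none of which is adjacent to itself, any two faces meet in at most one arc, any three meet in at most one point, and the nerve of the set of faces is flag-no-square. A wall system is tidy if all its cells are.
\end{dfn}

Since tidy cells are simply connected, a tidy wall system lifts to a tidy wall system in any finite cover.

\begin{lemma}\label{dual}
A closed $3$-manifold with a tidy wall system has a cubing whose vertex links are flag-no-square.
\end{lemma}

\begin{proof}
The faces of each cell cover its boundary and form the cell structure dual to their nerve. So the wall system is the $2$-skeleton of a cell decomposition that looks, near each vertex, like the decomposition of $\R^3$ into octants. The dual decomposition has one cube for each triple point, and its vertex links are the nerves of the cells.
\end{proof}

\subsection{A standard tiling of the boundary}

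Dranishnikov's subdivision of a simplicial $2$-complex bisects each edge and divides each triangle into ten. Each triangle receives three mutually adjacent interior vertices, one for each of its corners, and each of these is joined to its corner and to the midpoints of the two edges at that corner. The result is always flag-no-square \cite{Dr, PS}.

\begin{dfn}
Let $\Pi$ be a curve system in a closed surface. Triangulate the surface with $\Pi$ as a subcomplex, let $L_0$ be the barycentric subdivision, and let $L$ be Dranishnikov's subdivision of $L_0$. The $2$-cells dual to the vertices of $L$ are the \emph{tiles} of a \emph{standard tiling} for $\Pi$.
\end{dfn}

A standard tiling depends only on $\Pi$, but it completes every tidy wall system bounded by $\Pi$.

\begin{lemma}\label{tiling}
Suppose $Y$ has a tidy wall system with boundary $\Pi$, and give $\partial Y$ a standard tiling for $\Pi$. Each cell remains tidy when the pieces into which $\Pi$ cuts the tiles are counted as faces.
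\end{lemma}

\begin{proof}
Call the original faces \emph{inner} and the new ones \emph{outer}. Let $L^c$ and $L_0^c$ be the results of cutting $L$ and $L_0$ along $\Pi$. The nerve of the outer faces is $L^c$, and we identify outer faces with its vertices. Since $L^c$ is Dranishnikov's subdivision of $L_0^c$, it is flag-no-square.

Call a vertex of $L^c$ a \emph{corner} if it comes from a crossing. In $L_0$ the subcomplex $\Pi$ is full and no two crossings are adjacent. It follows that $\partial L^c$ is full in $L^c$, that corners are at least four edges apart along $\partial L^c$, and that any two boundary vertices adjacent to the same interior vertex are adjacent to each other.

An interior vertex of $L^c$ meets no inner face. A corner meets exactly two, each in an arc, and these three faces have a common point. Any other boundary vertex meets exactly one inner face, in an arc, and that inner face also meets its two neighbors in $\partial L^c$. So the faces of a cell intersect as required, and their nerve triangulates the sphere.

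If two adjacent outer faces meet an inner face $F$, then they span an edge of $\partial L^c$ and one of them is not a corner. So $F$ is the inner face along that edge. Together with the description of corners, this shows that every $3$-cycle in the nerve bounds a triangle. A cell with an outer face has more than four faces, so the nerve is not the boundary of a tetrahedron, and it is therefore flag.

Now consider a $4$-cycle containing both inner and outer faces. If some outer face in it has two inner neighbors, then it is a corner and those neighbors are adjacent. Two cases remain. If the cycle is $F,o,o',F'$ with $o,o'$ outer, we may assume that $o$ is not a corner, and then $o'$ meets $F$. If it is $F,o_1,o_2,o_3$, then either $o_2$ is an interior vertex and $o_1$ is adjacent to $o_3$, or $o_1,o_2,o_3$ are consecutive in $\partial L^c$. In the latter case one of $o_1,o_3$ is not a corner, so $o_2$ meets $F$. Thus every $4$-cycle has a diagonal.
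\end{proof}

%%%%%%%%%%%%%%%%%%%%%
\section{A universal graph}\label{sec:graph}
%%%%%%%%%%%%%%%%%%%%%

We will record curve systems by graphs, as Tait did for knot projections. Let $\Gamma$ be a finite graph in a closed oriented surface. Place a small disk at each vertex, and for each edge attach a rectangular \emph{band} along two opposite sides to the disks at its ends. The bands are taken to be disjoint. The parts of the boundaries of the vertex disks that lie outside the bands are the \emph{fixed arcs}.

\begin{dfn}
A \emph{state} of $\Gamma$ assigns to each edge one of three values: \emph{deleted}, \emph{kept} or \emph{crossed}. The \emph{curve system of the state} consists of the fixed arcs together with two arcs through the interior of each band that join its four corners. These are parallel to the attaching sides if the edge is deleted, parallel to the edge if it is kept, and diagonal if it is crossed.
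\end{dfn}

A \emph{padding} of a curve system is the result of finitely many moves of the following kind: in a disk disjoint from the current system, add either a circle or two circles that cross twice. If a curve system bounds a tidy wall system in $Y$, then so does any padding. Indeed, for each move we add, in a small half-ball, either a disk or two disks meeting in an arc. The new cells are balls with one face or with two adjacent faces, and the old cell gains one face or two adjacent faces that are disjoint from all its others. We call this \emph{capping}.

\begin{dfn}
A state is an \emph{insulated model} of a curve system $P$ if its curve system is isotopic to a padding of $P$, and some of the added crossing-free circles can be designated as \emph{buffers} so that the following \emph{contact graph} has no loops or multiple edges. It has a vertex for each buffer, and one further vertex $*$ for the union of all the other curves. It has an edge for each band that is not crossed, joining the vertices that contain the two arcs in that band.
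\end{dfn}

\begin{lemma}\label{bands}
Suppose $Y$ has a tidy wall system with boundary $P$, and let $\sigma$ be a state of a graph in $\partial Y$ that is an insulated model of $P$. Then the curve system of $\sigma$ bounds a tidy wall system whose cells remain tidy when the pieces into which it cuts the bands are counted as faces.
\end{lemma}

\begin{proof}
Cap off the padding and apply an isotopy. A face that caps a buffer meets no other face of the resulting wall system.

Within a cell, the pieces of bands are disjoint disks. A piece of a crossed band meets two adjacent faces and contains an endpoint of their common arc. Each of the two side pieces of an uncrossed band meets one face. The middle piece meets two faces, and these are distinct and disjoint because the contact graph has no loops and so one of them caps a buffer. Hence the nerve remains flag.

A new $4$-cycle without a diagonal must contain a middle piece and both of its neighbors $F$ and $F'$, where $F'$ caps a buffer. The fourth vertex meets $F'$, so it is another middle piece joining $F$ to $F'$. This gives a multiple edge in the contact graph, a contradiction.
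\end{proof}

Say that a piecewise smooth graph in a closed hyperbolic surface is \emph{$R$-bounded} if each unit ball in $\Hy^2$ meets its preimage in length at most $R$, and meets at most $R$ of the vertices and edges of that preimage. We allow the surface to be disconnected.

\begin{prop}\label{universal}
Let $S$ be a closed oriented hyperbolic surface, $\Phi$ a finite group of orientation-preserving isometries of $S$, and $R>0$. There are a $\Phi$-invariant graph $\calg\subset S$, a partition of its edges into pairs $\{e,e^*\}$ that are permuted freely by $\Phi$, and multisets $\mu(e)=\mu(e^*)$ of eight values, with the following property.

Let $S'\to S$ be a finite cover, $\calg'$ the preimage of $\calg$, and $P$ the curve system of a state of an $R$-bounded graph $\Gamma\subset S'$. Then there are states $\sigma_1,\dots,\sigma_8$ of $\calg'$, each an insulated model of $P$, such that
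\[
\{\sigma_1(e'),\dots,\sigma_8(e')\}=\mu(e)
\]
as multisets whenever $e'$ is an edge of $\calg'$ lying over $e$.
\end{prop}

So the frequencies of the three values on any one edge reveal nothing about $P$. The second step of the proof, which arranges this, is modeled on the masking of circuits in cryptography.

\begin{proof}
\emph{Step 1: a graph that carries every $P$.}
Choose finitely many small round circles in $S$, in general position, that cut $S$ into disks. There is a short interval through which the radii of their lifts to $S'$ can be varied independently without changing the isotopy class of the lifted arrangement. By the co-area inequality, each lifted circle has a radius in this interval for which it meets $\Gamma$ in general position and in at most $R'$ points. Here $R'$ does not depend on $S'$ or $\Gamma$.

After an isotopy, then, $\Gamma$ meets each of the original lifted circles at most $R'$ times, and it meets each complementary disk in a graph with boundedly many vertices and edges. Mark $R'$ points on each edge of the arrangement in $S$. A further isotopy makes $\Gamma$ cross the circles only at lifts of marked points. Up to isotopy relative to the boundary, there are now finitely many possibilities for the part of $\Gamma$ in a complementary disk.

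Draw all these possibilities in the disks of $S$, with piecewise geodesic edges, and let $\calg_0$ be the union of the drawings and their $\Phi$-translates. Subdivide $\calg_0$ so that it has no loops and $\Phi$ permutes its edges freely. Then $\Gamma$ is isotopic to a subgraph of the preimage $\calg_0'$, with each edge of $\Gamma$ becoming a path. Give one edge of each such path the value of the corresponding edge of $\Gamma$, keep the rest of the path, and delete all other edges. This gives a state $\sigma_0$ of $\calg'_0$ whose curve system is $P$ together with a circle around each unused vertex.

\emph{Step 2: masking.}
Form $\calg_1$ by replacing each edge $uv$ of $\calg_0$, equivariantly, with two parallel \emph{branches}. A branch is a path $u,x,y,z,v$ together with a chord $xz$. Pair the corresponding edges of the two branches.

Suppose that $\sigma_0$ has the value $s$ on a lift of $uv$. We assign values to its replacement by making three binary choices. First choose one branch to be \emph{active}. In it, keep $ux$ and $zv$ and delete $xz$. Second, give the value $s$ to one of its edges $xy$, $yz$, and keep the other. In the remaining branch, delete $ux$ and $zv$ and keep $xz$. Third, choose a value $s'\neq s$ and give it to both $xy$ and $yz$ in that branch.

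The active branch has the same effect as a single edge with value $s$. The other branch contributes two circles in a disk disjoint from all other curves, and these either are disjoint or cross twice. Numbering the eight possibilities for each edge, we obtain eight states of $\calg_1'$, each of which gives a padding of $P$.

Over these eight states, each of $ux$, $zv$ and $xz$ is kept four times and deleted four times. Each of $xy$ and $yz$ is kept four times, deleted twice and crossed twice. These counts depend neither on $s$ nor on the branch.

\emph{Step 3: insulation.}
A \emph{switch} is the $1$-skeleton of a regular hexagon of side two, divided into $24$ equilateral triangles, with two opposite corners as its ends. Its ends are at distance four, and no triangle has two edges on its boundary. Form $\calg$ by replacing each edge $uv$ of $\calg_1$ with the planar graph consisting of switches from $u$ to $v$, from $u$ to a new vertex $p$, and from a new vertex $q$ to $v$, together with an edge $pq$. Do this compatibly with $\Phi$ and with the pairing, so that the edges of $\calg$ inherit a pairing.

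Translate states as follows. If $uv$ is deleted, delete everything. If it is kept, keep all edges of the switch from $u$ to $v$ and delete the rest. If it is crossed, delete that switch, keep the other two, and cross $pq$.

In each case the curve system changes by an isotopy and by the addition of circles: one inside each triangle of a kept switch, and one around each new vertex that lies on no kept switch. Let these circles be the buffers. A kept switch contributes its planar dual to the contact graph, with $*$ as the outer region. The deleted edges contribute themselves, with $u$ and $v$ identified to $*$. By the two properties of a switch noted above, neither creates a loop or a multiple edge. So our eight states become insulated models of $P$.

Finally, the value of an edge of $\calg'$ is a fixed function of the value of the edge of $\calg_1'$ that it helps to replace. The multisets of Step 2 therefore determine the multisets $\mu(e)$.
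\end{proof}

%%%%%%%%%%%%%%%%%%%%%
\section{Cubing finite covers}\label{sec:cubing}
%%%%%%%%%%%%%%%%%%%%%

Fix a closed hyperbolic surface $S$ and a finite group $\Phi$ of orientation-preserving isometries such that $S/\Phi$ is a sphere with three cone points. Since this orbifold is rigid, $S$ has only one $\Phi$-invariant hyperbolic structure up to isotopy.

Let $\Lambda_D$ be the orientation-preserving subgroup of the reflection group of the right-angled dodecahedron. It preserves a coloring of the dodecahedral tiling of $\Hy^3$ in which adjacent dodecahedra are black and white.

Recall that if $Y$ is a compact hyperbolic manifold with convex boundary, then the developing map embeds $\widetilde Y$ in $\Hy^3$ as a convex set. The hull in the next proof is the one used by Scott \cite{Scott} and by Agol, Long and Reid \cite{ALR}.

\begin{lemma}\label{hull}
There is a constant $R$ with the following property. Let $Y$ be a compact connected hyperbolic $3$-manifold with non-empty, smooth, strictly convex boundary and with holonomy in $\Lambda_D$. Suppose $\partial Y$ is identified with a finite cover of $S$ by a $3$-bilipschitz diffeomorphism. Then $Y$ has a tidy wall system whose boundary is the curve system of a state of an $R$-bounded graph.
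\end{lemma}

\begin{proof}
A geodesic ray crosses infinitely many planes of the tiling, and their visual diameters from its initial point tend to zero. So it crosses one that lies at positive distance from the half-space perpendicular to the ray and behind its initial point. This is an open condition on the ray. By cocompactness it happens within a uniform distance $D$.

Let $\widetilde C$ be the intersection of all closed half-spaces of the tiling that contain $\widetilde Y$ in their interiors. This is a convex union of dodecahedra, and each outward normal ray from $\partial\widetilde Y$ leaves it exactly once, within distance $D$. So there is a homeomorphism from $C=\widetilde C/\pi_1Y$ to $Y$ that restricts on the boundary to the nearest-point projection.

The pentagons that do not lie in $\partial C$ form a wall system. Each cell is a dodecahedron, and its nerve is a full subcomplex of the icosahedron. So the system is tidy. Its boundary separates the black pentagons of $\partial C$ from the white ones.

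A vertex of $\partial C$ lies in one, two or four dodecahedra, and it is a crossing in the last case only. Define a graph with a vertex at the center of each black pentagon of $\partial C$, a kept edge across each side shared by two of these, and a crossed edge through each crossing. The curve system of this state is isotopic to the boundary of the wall system, padded by a circle around each vertex where three black pentagons meet. Cap off these circles.

Nearest-point projection does not increase lengths, and a set of radius $3$ in $\partial\widetilde Y$ has preimage in a ball of radius $3+D$. Such a ball meets boundedly many dodecahedra. So the image of the graph is $R$-bounded for a universal $R$.
\end{proof}

Apply Proposition \ref{universal} to $S$, $\Phi$ and this $R$. Draw the bands of $\calg$ on $S\times\{1\}$, and form $W$ from $S\times[0,1]$ by gluing the band of each edge $e$ to the band of $e^*$. We glue $\Phi$-equivariantly, by maps that reverse orientation and take attaching sides to attaching sides. Such a map matches the arcs in the two bands whenever the two edges have the same value.

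Topologically, $W$ is $S\times[0,1]$ with $1$-handles attached. Its boundary consists of $S\times\{0\}$ and another surface $\partial_+W$. The fixed arcs and the boundaries of the bands form a curve system $\Pi\subset\partial_+W$. Choose a $\Phi$-invariant standard tiling for $\Pi$, with $m$ tiles, and let
\[
Z=\bigl((\Z/2)^m\times W\bigr)/\sim,
\]
where $(a,x)\sim(a+\mathbf e_j,x)$ whenever $x$ lies in the $j$th tile. This is a compact, connected, orientable $3$-manifold bounded by copies of $S$. We call the images of the tiles \emph{mirrors}.

\begin{lemma}\label{Z}
The manifold $Z$ has a hyperbolic metric with totally geodesic boundary in which the mirrors are totally geodesic and meet orthogonally. Each boundary component is isometric to $S$ by a map isotopic to the given identification.
\end{lemma}

\begin{proof}
Let $W'$ be the double of $W$ along $S\times\{0\}$. It is aspherical, and $\pi_1W'$ is the free product of $\pi_1S$ and a free group. The double $DZ$ of $Z$ finitely covers the orbifold obtained from $W'$ by declaring each tile to be a mirror.

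Let $\widetilde L$ be the triangulation dual to the tiling of the boundary of the universal cover of $W'$. Its components cover flag-no-square complexes, so it is flag-no-square. By the reflection trick \cite[Chapter 11]{Davis}, $DZ$ is aspherical and $\pi_1DZ$ is a torsion-free subgroup of $\mathcal W\rtimes\pi_1W'$, where $\mathcal W$ is the right-angled Coxeter group of $\widetilde L$. By Gromov's no-square criterion \cite{Gromov, Davis}, the Davis complex of $\mathcal W$ has an invariant $\mathrm{CAT}(-1)$ metric with finitely many shapes of cell. The group $\pi_1DZ$ acts on it. Vertex stabilizers embed in $\pi_1W'$, and all other point stabilizers are trivial, because $\pi_1W'$ acts freely on $\widetilde L$. Every element is semisimple, and the set of translation lengths is discrete \cite{Bridson}.

Suppose that $\Z^2<\pi_1DZ$. If a non-trivial element of $\Z^2$ is elliptic, then its fixed set is a single vertex, and so $\Z^2$ embeds in $\pi_1W'$. This is impossible. Otherwise $\Z^2$ acts faithfully by translations on a common axis, contradicting discreteness. So $DZ$ is hyperbolic, by geometrization.

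The finite group generated by $(\Z/2)^m$, $\Phi$ and the doubling involution acts smoothly on $DZ$. By \cite[Theorem H]{DL} we may assume that it acts by isometries. The boundary of $Z$ and the mirrors are then the fixed sets of commuting reflections. The metric on each boundary component is $\Phi$-invariant, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{embedding}]
We may assume that $M$ is orientable. Let $Z^+$ be the closed $1$-neighborhood of $Z$ in the cover of $DZ$ corresponding to $\pi_1Z$. Let $Z^-$ be the complement in $Z$ of a thin open collar of constant width that misses the mirrors. Then $\partial Z^+$ is strictly convex and $\partial Z^-$ is strictly concave.

Apply Theorem \ref{embedding} to $Z^+$ and $\Lambda=\pi_1M$, with $\epsilon$ small. We obtain finite covers $Z_1^-\subset Z_1\subset Z_1^+$ and a perturbed metric for which $Z_1^+$ embeds isometrically in the cover of $M$ corresponding to $\pi_1Z_1^+$. Since $\pi_1M$ is LERF \cite{Agol}, $Z_1^+$ embeds in a finite cover $M_1$ of $M$ \cite{Scott}.

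Let $Y=M_1-\mathrm{int}\,Z_1^-$. If the collar is thin and $\epsilon$ is small enough, then $\partial Y$ is strictly convex and $2$-bilipschitz to a cover of $S$. It is also incompressible. Apply Theorem \ref{embedding} to each component of $Y$, now with $\Lambda=\Lambda_D$. Taking several copies of the resulting covers, we obtain a cover $Y'\to Y$ of constant degree whose components satisfy the hypotheses of Lemma \ref{hull}.

By that lemma and Proposition \ref{universal}, there are eight states of the preimage of $\calg$ in $\partial Y'$ to which Lemma \ref{bands} applies. Let $Y''$ consist of eight copies of $Y'$, carrying these eight states and the corresponding wall systems.

Let $Y^+$ be the compact manifold obtained by cutting $M_1$ along the mirrors of $Z_1$. Its boundary covers $\partial_+W$. Cutting further along the lifts of the bands leaves $Y$ with a collar attached, which we identify with $Y$. So $Y^+$ is obtained from $Y$ by gluing the bands in $\partial Y$ in pairs, and a band $b$ lying over $e$ is always glued to a band $b^*$ lying over $e^*$.

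We have no control over where $b^*$ is. However, $\mu(e)=\mu(e^*)$, so each of the three values occurs equally often among the lifts of $b$ to $Y''$ and among the lifts of $b^*$. Choose a value-preserving bijection between these two sets of lifts, and glue accordingly. Doing this for every pair produces a finite cover $\widehat Y\to Y^+$.

The walls of $Y''$ match across the glued bands, and together with the bands they form a wall system in $\widehat Y$. It is tidy by Lemma \ref{bands}. Its boundary is exactly the preimage of $\Pi$, whatever the states were.

Each component of $Y^+$ is $\pi_1$-injective in $M_1$. To see this, interpolate across $Z_1^+-Z_1$ between the metric lifted from $Z^+$ and the metric of $M_1$. For small $\epsilon$ this gives a negatively curved metric on $M_1$ in which the mirrors are totally geodesic and orthogonal, so that $Y^+$ is locally convex.

Since $\pi_1M_1$ is LERF, there is therefore a finite regular cover $M_2\to M_1$ in which every elevation of a component of $Y^+$ factors through a component of $\widehat Y$. Choose such a factorization for each elevation and pull back the wall system. On both sides of any mirror of $M_2$ the walls end along the preimage of $\Pi$, so they match. Together with the mirrors they form a wall system in $M_2$, which is tidy by Lemma \ref{tiling}. Lemma \ref{dual} completes the proof.
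\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
By \cite[Theorem 1.1]{Agol}, the cube complex of Theorem \ref{main} has a special finite cover $M'$. The cells of its wall system give (1), by \cite{Andreev}. Gromov's link conditions give (2) and (3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%
\section{Splittings and relative deformations}\label{sec:deform}
%%%%%%%%%%%%%%%%%%%%%

Let $N$ be as in Theorem \ref{embedding}. Write $G=\mathrm{PSL}_2(\C)$, let $\g$ be its Lie algebra, and regard $K=\pi_1N$ as a convex cocompact subgroup of $G$. In this section we split a finite-index subgroup of $K$ over a free subgroup $A$, and we find many deformations that do not deform $A$.

\subsection{A splitting over free factors}

A finitely generated subgroup of a free group is \emph{strictly compressed} if every subgroup that properly contains it has larger rank.

\begin{lemma}\label{splitting}
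After replacing $N$ by a finite cover, we have
\[
K=\langle H,t\mid t^{-1}at=\phi(a),\ a\in A\rangle,
\]
where $H$ is a finitely generated free group, $A$ and $B=\phi(A)$ are free factors of $H$, the pair $\{A,B\}$ is malnormal in $H$, and $A*tBt^{-1}$ is strictly compressed in the free group $F=H*\langle t\rangle$.
\end{lemma}

\begin{proof}
A lattice containing $K$ virtually fibers \cite{Agol}, so we may assume that $K$ lies in the fundamental group of a closed fibered hyperbolic manifold. The limit set of $K$ is not the whole sphere. So $K$ meets the fiber group in a subgroup of infinite index, which is free. As $K$ contains a closed surface group, it is not contained in the fiber group. Thus $K=\mathbb F\rtimes\langle t_1\rangle$ with $\mathbb F$ free.

Linton \cite[Theorem 4.1]{Linton} proved that a finitely generated group of this form is an HNN extension of a finitely generated subgroup of $\mathbb F$ along two free factors of that subgroup. So $\mathbb F$ is an amalgam of a bi-infinite chain of finitely generated free groups $F_j$, along subgroups $A_j=t_1^{-j}A_0t_1^j$ of some rank $n$, where $A_{j-1}$ and $A_j$ are free factors of $F_j$. For $j\le l$ let $H_{j,l}=\langle A_j,F_{j+1},\dots,F_l\rangle$. Each of these groups is a free factor of those with larger index intervals.

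The subgroup $A_0$ is quasiconvex in $K$, by a theorem of Thurston \cite[Proposition 7.1]{Morgan}. So $A_0\cap gA_0g^{-1}\neq1$ for only finitely many double cosets $A_0gA_0$ \cite{GMRS}. Hence there is $k\geq 1$ such that, for $l-j\geq k$, no non-trivial element is conjugate in $\mathbb F$ into both $A_j$ and $A_l$.

Let $T=(4n+1)k$, and pass to the subgroup of index $T$ generated by $\mathbb F$ and $t=t_1^T$. It has the stated presentation with $H=H_{0,T}$, $A=A_0$ and $B=A_T$. Free factors are malnormal, and $T\geq k$, so the pair $\{A,B\}$ is malnormal.

\begin{claim}
A subgroup $L<H$ that contains $A$ and a conjugate of $B$ has rank at least $2n$.
\end{claim}

Suppose the rank is less than $2n$. By Kurosh's theorem, the non-trivial intersections of $L$ with conjugates of $H_{0,j}$ form a free factor system of $L$, which increases with $j$. The sum of $2\,\mathrm{rank}-1$ over the conjugacy classes in such a system is less than $4n$, and it increases whenever the system does. So for some $j$ with $j+k<T$ the systems for $j$ and $j+k$ coincide.

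An element of $L$ that is conjugate in $H$ into $A_{j+k}$ is then conjugate into both factors of $H=H_{0,j}*_{A_j}H_{j,T}$. It is therefore conjugate into $A_j$, and so it is trivial. Thus $L$ acts with trivial edge stabilizers on the Bass--Serre tree of the splitting of $H$ over $A_{j+k}$. The group $A$ and the conjugate of $B$ are free factors of the stabilizers of vertices in different orbits. So the rank of $L$ is at least $2n$, which proves the claim.

Now let $L<F$ contain $A*tBt^{-1}$ and have rank at most $2n$. In the corresponding cover of the rose of $F$, consider the $t$-edge leaving the basepoint, and the components of the preimage of the rose of $H$ that contain its two ends. If these coincided, the claim would give $L$ rank at least $2n+1$. So they are distinct, and their union with the $t$-edge carries a free factor of $L$ that has $A*tBt^{-1}$ as a free factor. Comparing ranks gives $L=A*tBt^{-1}$.
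\end{proof}

Let $r$ be the rank of $H$, let $n$ be the rank of $A$, and set $d=r+1-2n$. Let
\[
I=\{hA\mid h\in H\}\cup\{ht^{-1}A\mid h\in H\}\subset K/A.
\]
As an $H$-set, $I$ is $H/A\sqcup H/B$. Let $\calt$ be the Cayley tree of $H$ for a fixed basis. For $i\in I$, let $\calt_i$ be the $1$-neighborhood in $\calt$ of the convex hull of the corresponding coset $hA$ or $hB$. For a vertex, edge or finite subtree $\Delta$, define a finite set $I_\Delta$ as follows: $I_v=\{i\mid v\in\calt_i\}$ for a vertex, $I_e=I_v\cap I_w$ for an edge $e=(v,w)$, and $I_\Delta=\bigcup_{v\in\Delta}I_v$ for a subtree. Write $J=I_1$. This set contains $A$, $t^{-1}A$, and $sA$ for each basis element $s$.

By malnormality there is $\ell$ such that distinct subtrees $\calt_i$ share no path of length $\ell$. Therefore:
\begin{equation}\label{overlap}
|I_e\cap I_{e'}|\le1\quad\text{whenever $e$ and $e'$ are at distance at least $\ell$.}
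\end{equation}

\subsection{Infinitesimal deformations}

Let $\calm$ be the kernel of the augmentation $\Q[I]\to\Q$. It is the quotient of the augmentation kernel of $\Q[H\sqcup Ht^{-1}]$, a free $\Q[H]$-module of rank $r+1$, by the $2n$ relations $a-1$ and $(b-1)t^{-1}$, where $a$ and $b$ run over bases of $A$ and $B$. Tensoring with $\g^*$, on which $H$ acts by the coadjoint representation, gives a presentation of $\calm\otimes\g^*$ by a $6n\times3(r+1)$ matrix $\mathsf P$ over $\C[H]$.

Let $Q$ be either $K$ or a finite quotient of $K$. Let $H$ act on $\ell^2(Q)$ by $(h\psi)(q)=\psi(qh)$, and set
\[
\calz_Q=\Hom_H(\calm\otimes\g^*,\ell^2(Q))=\ker\mathsf P\subset\ell^2(Q)^{3(r+1)}.
\]
Let $V=\g^J/\g$, the quotient by the diagonal. Its dual $V^*$ is the subspace of $\calm\otimes\g^*$ consisting of the elements supported on $J$. So evaluation at $q\in Q$ defines a linear map $\ev_q\co\calz_Q\to V$.

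\begin{lemma}\label{l2}
The von Neumann dimension of $\calz_K$ is $3d$, and $\ev_1\co\calz_K\to V$ is onto.
\end{lemma}

\begin{proof}
For a free group, the division closure of the rational or complex group algebra in the algebra of affiliated operators is a division ring \cite{Linnell}. Ranks over it compute von Neumann dimensions, and it is isomorphic to the division closure in the Mal'cev--Neumann series field (see \cite{Lewin} and \cite[\S 2]{JZ2}).

Jaikin-Zapirain \cite[Corollaries 1.2 and 1.4]{JZ2} proved that a strictly compressed subgroup $L$ of a free group $F$ is $L^2$-independent and $L^2$-closed. This means that the natural presentation matrix of the augmentation kernel of $\Q[F/L]$ has rank equal to $\mathrm{rank}\,L$ over the division ring, and that this module embeds in a vector space over the division ring. For $L=A*tBt^{-1}$, this module and its presentation are induced from $\calm$ and its presentation. So the presentation matrix of $\calm$ has rank $2n$ over the Mal'cev--Neumann field $\cale=\C((H))$, and $\calm\otimes\C$ embeds in $\cale^d$.

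For any finite-dimensional complex representation $U$ of $H$, the rule $\sum h\otimes u_h\mapsto\sum h\otimes h^{-1}u_h$ identifies $\cale\otimes U$, with the diagonal action, with $\cale^{\dim U}$. Taking $U=\g$ shows that $\mathsf P$ has rank $6n$, which gives the dimension.

Taking $U=\g^*$ shows that $\calm\otimes\g^*$ embeds in $\cale^{3d}$. So homomorphisms to the division ring separate its points. After clearing denominators, so do homomorphisms to $\ell^2(H)$, and hence to $\ell^2(K)$. Thus each non-zero $\lambda\in V^*$ has non-zero image under some element of $\calz_K$. After a left translation, that image does not vanish at $1$. Hence $\lambda\circ\ev_1\neq0$.
\end{proof}

\begin{lemma}\label{finite}
There is a finite quotient $Q$ of $K$ such that every subspace of $\calz_Q$ of dimension at least $3d|Q|$ is mapped onto $V$ by some $\ev_q$.
\end{lemma}

\begin{proof}
Let $Q$ run through the quotients of $K$ by a nested sequence of finite-index normal subgroups with trivial intersection. L\"uck approximation holds for matrices over complex group algebras \cite{JZ1}, so $\dim\calz_Q/|Q|\to3d$.

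We first check that the matrix entries of the orthogonal projections $p_Q$ onto $\calz_Q$ converge to those of $p_K$. For small $c>0$, the operator $(1-c\,\mathsf P^*\mathsf P)^j-p_Q$ is positive and commutes with left translations. So its entries are bounded by its normalized trace. For fixed $j$ this trace converges to the trace of the corresponding operator for $K$, and that tends to zero as $j\to\infty$. Each entry of $(1-c\,\mathsf P^*\mathsf P)^j$ is eventually independent of $Q$, and the convergence follows.

The map $\ev_q$ is a fixed linear function of the coordinates at finitely many points $qh$. By Lemma \ref{l2} and the convergence above, there are $c_1,c_2>0$ such that the following hold for all large $Q$. For each $q$ and each unit $\lambda\in V^*$, the functional $\lambda\circ\ev_q$ has squared norm at least $c_1$ on $\calz_Q$. Also $\sum_q\|\ev_q z\|^2\le c_2\|z\|^2$ for all $z\in\calz_Q$.

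Suppose that no $\ev_q$ maps the subspace $U\subset\calz_Q$ onto $V$, and choose unit vectors $\lambda_q$ with $\lambda_q\circ\ev_q=0$ on $U$. If $z_1,\dots,z_\kappa$ is an orthonormal basis for the orthogonal complement of $U$ in $\calz_Q$, then
\[
c_1|Q|\le\sum_q\sum_{j}|\lambda_q(\ev_qz_j)|^2\le c_2\kappa.
\]
If $\dim U\geq3d|Q|$ then $\kappa=o(|Q|)$, which is a contradiction for large $Q$.
\end{proof}

\subsection{Actual deformations}

Fix $Q$ as in Lemma \ref{finite}. A \emph{cocycle} is a map $\beta\co Q\times K\to G$ satisfying $\beta(q,kk')=\beta(q,k)\beta(qk,k')$. The basic example is $\beta_0(q,k)=k$. For a cocycle $\beta$, let $\calv_\beta$ be the set of cocycles that agree with $\beta$ on $Q\times A$. For $\beta'\in\calv_\beta$ and $i=kA\in I$, the element
\[
E_{q,i}(\beta')=\beta'(q,k)\beta(q,k)^{-1}
\]
does not depend on the choice of $k$, and it is trivial when $i=A$.

\begin{prop}\label{generic}
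There are cocycles $\beta$ arbitrarily close to $\beta_0$ such that $\calv_\beta$ is a manifold near $\beta$ and, for every $q\in Q$, the map
\[
(E_{q,i})_{i\in J-\{A\}}\co\calv_\beta\to G^{J-\{A\}}
\]
is a submersion at $\beta$.
\end{prop}

\begin{proof}
Let $K'$ be the kernel of $K\to Q$. The cocycles form a complex algebraic set isomorphic to $\Hom(K',G)\times G^{|Q|-1}$. By Marden's stability theorem \cite{Marden}, every representation of $K'$ near the inclusion is a quasiconformal deformation. These deformations are parametrized holomorphically by the product of $G$ with a ball of Beltrami differentials, so their Zariski closure is irreducible. Hence just one irreducible component $\calv$ of the set of cocycles passes through $\beta_0$. It is invariant under the action of $Q$ by left translation in the first variable, since that action fixes $\beta_0$.

Let $\calu\subset\calv$ be the set of smooth points that lie on no other component and at which restriction to $Q\times A$ has maximal rank. It is Zariski open, dense and $Q$-invariant. For $\beta\in\calu$, the fiber $\calv_\beta$ is a manifold near $\beta$, by the constant rank theorem.

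Now $\calv_\beta$ is cut out of the manifold $G^{(r+1)|Q|}$ of cocycles on $Q\times F$ by prescribing the values at $(q,a)$ and at $(q,t\phi(a)t^{-1})$, for $a$ in a basis of $A$. These are $6n|Q|$ scalar equations. So the tangent space $T_\beta$ of $\calv_\beta$ at $\beta$ has dimension at least $3d|Q|$.

At $\beta_0$, the kernel of the derivative of these equations consists of the functions $z\co Q\times K\to\g$ that vanish on $Q\times A$ and satisfy $z(q,kk')=z(q,k)+\Ad(k)z(qk,k')$. This space is identified with $\calz_Q$ by letting $z$ send $kA-k'A$ to $z(\cdot,k)-z(\cdot,k')$. Then $\ev_q(z)$ is the class of $(z(q,k))_{kA\in J}$.

Let $\beta\to\beta_0$ in $\calu$, along a sequence for which $T_\beta$ converges. The limit is a subspace of $\calz_Q$ of dimension at least $3d|Q|$. By Lemma \ref{finite}, the submersion condition therefore holds for some $q$ and some $\beta\in\calu$. For each $q$ this condition defines a Zariski open subset of $\calu$, and $Q$ permutes these subsets transitively. So they are all non-empty, and their intersection is dense in $\calv$.
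\end{proof}

%%%%%%%%%%%%%%%%%%%%%
\section{Embedding in lattices}\label{sec:lattices}
%%%%%%%%%%%%%%%%%%%%%

Fix $\beta$ as in Proposition \ref{generic}, and let $X=Q\times\Lambda\backslash G$ with its uniform probability measure. The group $K$ acts on $X$ on the right, preserving this measure, by
\[
(q,x)\cdot k=(qk,x\beta(q,k)).
\]
Our aim is to approximate this action by an action on a finite set. We first construct a continuous solution of a system of gluing equations, and then replace it by one that involves only finitely many data.

For $g\in G$ write $(q,x)\circ g=(q,xg)$. A left-invariant Riemannian metric on $G$ gives a metric on $X$, in which different components are infinitely far apart. For $v\in H$ set $d_v(y,y')=\mathrm{dist}(y\cdot v,y'\cdot v)$. The metrics belonging to adjacent vertices of $\calt$ are uniformly bilipschitz.

\subsection{The gluing equations}

A \emph{field} is a map $x\co H\cup Ht^{-1}\to X$ such that $x(ka)=x(k)\cdot a$ for all $a\in A$. The coordinates $y_i=x(k)\cdot k^{-1}$, for $i=kA$, identify the set of fields with $X^I$. The group $H$ acts on fields by $(hx)(k)=x(h^{-1}k)$, and this preserves the product measure. If $u$ is a function of finitely many coordinates, we write $u|_v$ and $u|_e$ for its \emph{marginals}, obtained by integrating out the coordinates that are not in $I_v$ or $I_e$.

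\begin{dfn}
A \emph{chain} is a finite formal sum of pairs $(v,f)$, where $f$ is a bounded measurable function on $X^{I_v}$. Pairs are additive in $f$ and are identified with their $H$-translates. Translating every term to the vertex $1$, we regard a chain as a function on $X^J$. The \emph{boundary} is defined by
\[
\partial(v,f)=\sum_e(e,f|_e),
\]
summed over the oriented edges leaving $v$. Here pairs $(e,D)$ are subject to the same identifications, and reversing $e$ changes the sign. A \emph{cycle} is a chain with zero boundary.
\end{dfn}

Thus a function $f$ on $X^J$ is a cycle if and only if, for each basis element $s$, the functions $f$ and $sf$ have the same marginal on $X^{J\cap sJ}$.

The \emph{diameter} of a point of $X^J$ is the $d_1$-diameter of its set of coordinates. A chain has \emph{width} at most $\delta$ if it vanishes at almost every point of diameter greater than $\delta$. A function is \emph{simple} if it is a finite linear combination of indicator functions of product sets. It is \emph{balanced} if all its one-variable marginals vanish, and \emph{normalized} if they all equal $1$.

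For a finite subtree $\Delta$ and a function $u$ on $X^{I_\Delta}$, let $[\Delta,u]=\sum_{v\in\Delta}(v,u|_v)$. The interior edges cancel, so
\begin{equation}\label{stokes}
\partial[\Delta,u]=\sum_{e\text{ leaving }\Delta}(e,u|_e).
\end{equation}

Below, the constants $C_0,C_1,C_2,C_3$ do not depend on $\delta$.

\begin{lemma}\label{continuous}
For all small $\delta$ there is a continuous normalized cycle $f\geq0$, of width at most $C_0\delta$, that is positive at all points of diameter at most $\delta$.
\end{lemma}

\begin{proof}
Choose $z=(q,x_0)\in X$ uniformly at random. Independently choose $\beta'\in\calv_\beta$, according to a smooth density that is positive exactly on the open ball of radius $C\delta$ about $\beta$. Then $x(k)=(qk,x_0\beta'(q,k))$ is a field. Its law is $H$-invariant and each of its coordinates is uniform, because $\beta'$ also defines a measure-preserving action on $X$.

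The coordinates are $y_i=z\circ E_{q,i}(\beta')$. By Proposition \ref{generic}, those indexed by $J$ have a continuous joint density $f$, and it has the required positivity if the constant $C$ is large enough. Invariance of the law implies that $f$ is a cycle.
\end{proof}

\begin{lemma}\label{filling}
Let $e$ be an edge leaving $v$, and let $U\subset X$ be a $d_v$-ball of radius $\rho$. If $D$ is a simple balanced function on $X^{I_e}$ supported in $U^{I_e}$, then $(e,D)=\partial h$ for a simple balanced chain $h$ of width at most $C_1\rho$. Moreover $\|h\|_\infty\le C(\rho)\|D\|_\infty$.
\end{lemma}

\begin{proof}
Let $\Delta$ consist of the vertices within distance $\ell$ of $v$ that lie on the same side of $e$ as $v$. Let $u$ be the product of $D$ with the uniform probability density on $U$ in each of the remaining coordinates of $I_\Delta$. Then $u|_e=D$. If $e'$ is any other edge leaving $\Delta$, then $u|_{e'}=0$, by \eqref{overlap} and because $D$ is balanced. By \eqref{stokes} we may take $h=[\Delta,u]$.
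\end{proof}

\begin{lemma}\label{approx}
The cycle $f$ of Lemma \ref{continuous} is a uniform limit of simple normalized cycles of width at most $C_2\delta$.
\end{lemma}

\begin{proof}
For a finite measurable partition $\calp$ of $X$, let $\mathsf E_\calp$ denote averaging over the cells of $\calp$ in every coordinate. As the mesh of $\calp$ tends to zero, the simple normalized chains $\mathsf E_\calp f$ converge uniformly to $f$ and eventually have width at most $2C_0\delta$. It suffices to express $\partial\mathsf E_\calp f$ as the boundary of a simple balanced chain of width $O(\delta)$ whose norm tends to zero.

For a basis element $s$, let $e=(1,s)$ and $f_e=f|_e=(sf)|_e$. The term of $\partial\mathsf E_\calp f$ on $e$ is $\mathsf E_\calp f_e-\mathsf E_{\calp'}f_e$, where $\calp'=\calp\cdot s^{-1}$. Let $\calp''$ be the common refinement of $\calp$ and $\calp'$. We treat $\mathsf E_\calp f_e-\mathsf E_{\calp''}f_e$; the same argument applies with $\calp'$ in place of $\calp$.

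Changing the partition in one coordinate at a time writes this difference as a sum of simple functions $D_i$, for $i\in I_e$, each of which tends uniformly to zero. The integral of $D_i$ over any cell of $\calp$ in the $i$th coordinate is zero. The $i$th one-variable marginal of $D_i$ is also zero, since that of $f_e$ is constant. So $D_i$ remains balanced when its $i$th coordinate is restricted to any union of cells of $\calp$.

Group the cells into classes of diameter at most $\delta$, with the number of classes bounded independently of the mesh. This divides $D_i$ into boundedly many pieces, each satisfying the hypotheses of Lemma \ref{filling} with a fixed $\rho=O(\delta)$.
\end{proof}

These approximations may be slightly negative where $f$ is small. We correct this by adding a small multiple of one fixed cycle, in the spirit of the absorbing method in combinatorics. To build that cycle we need to spread a configuration out along the tree so that it decays. For fixed $q\in Q$, $v\in H$ and $\xi\in\g$, set $|\xi|_v=|\Ad(\beta(q,v))^{-1}\xi|$. This is the infinitesimal form of $d_v$ on the $q$th component of $X$.

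\begin{lemma}\label{decay}
For each $q\in Q$ there is a linear extension map $\g^J\to\g^I$, and there are constants $C$ and $\theta<1$, such that for all $v\in H$
\[
\max_{i,j\in I_v}|\xi_i-\xi_j|_v\le C\theta^{|v|}\max_{i,j\in J}|\xi_i-\xi_j|_1.
\]
\end{lemma}

\begin{proof}
Let $V_v=\g^{I_v}/\g$ and $V_e=\g^{I_e}/\g$. The derivatives of the $E_{q,i}$ define maps from $T_\beta$ to these spaces. The cocycle identity gives
\[
E_{q,vi}=E_{q,vA}\;\beta(q,v)\,E_{qv,i}\,\beta(q,v)^{-1}.
\]
So $\Ad(\beta(q,v))$ identifies the map $T_\beta\to V_v$ for $q$ with the map $T_\beta\to V_1$ for $qv$. In particular all these maps are onto, by Proposition \ref{generic}.

Fix an inner product on $T_\beta$, and give $V_v$ and $V_e$ the quotient inner products. Since $Q$ is finite, the norm on $V_v$ is uniformly comparable with $\max|\xi_i-\xi_j|_v$. For the same reason, the paths of a given length carry only finitely many configurations of these spaces, up to isometry.

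Extend $\xi$ outward from the vertex $1$. On crossing an edge $e=(v,w)$, choose the values on $I_w-I_e$ so as to minimize the norm in $V_w$. These values have not yet been assigned, because each $\calt_i$ is connected.

Let $\lambda_v\in V_v^*$ and $\lambda_e\in V_e^*$ be the functionals dual to $\xi$ under the inner products. We view them as $\g^*$-valued functions on $I$ with sum zero, supported on $I_v$ and $I_e$. Then $\lambda_e$ is the orthogonal projection of $\lambda_v$ to $V_e^*$, and minimality says that $\lambda_w=\lambda_e$. So norms do not increase along an outward path.

If the norm is constant along a path whose first and last edges are at distance $\ell$, then $\lambda$ is constant along it. By \eqref{overlap} it is supported on at most one point, and so it is zero. The composite of the projections along such a path therefore has norm less than $1$. By finiteness this bound is uniform.
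\end{proof}

\begin{lemma}\label{absorber}
For all small $\delta$ there is a simple balanced cycle $g$ of width at most $C_3\delta$ such that $g\geq0$ at points of diameter greater than $\delta$, and $g\geq1$ at points with diameter in $(\delta,C_2\delta]$.
\end{lemma}

\begin{proof}
Let $y\in X^J$ have diameter at most $C_2\delta$. Write $y_i=z\circ\exp\xi_i$, where $z=y_A$ and $\xi_i=O(\delta)$, and extend $\xi$ by Lemma \ref{decay}. There is a ball $\Delta$ about $1$ in $\calt$, independent of $y$ and $\delta$, such that $|\xi_i-\xi_j|_v\le\delta/(10C_1)$ whenever $e=(v,w)$ leaves $\Delta$ and $i,j\in I_e$.

For $i\in I_\Delta$ and $0\le\tau\le1$, let $y_i(\tau)=z\circ\exp(\tau\xi_i)$. All these $\xi_i$ are $O(\delta)$, so the non-linear errors are $O(\delta^2)$. Hence for small $\delta$, every $\tau$, and every edge $e=(v,w)$ leaving $\Delta$, the points $y_i(\tau)$ with $i\in I_e$ have $d_v$-diameter at most $\delta/(5C_1)$.

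Take $\eta$ much smaller than $\delta$. Pass from $y(0)$ to $y(1)$ along a fine subdivision of $[0,1]$, advancing one coordinate at a time by a distance at most $\eta$. Replace each point by the uniform probability density on the $\eta$-ball about it. This gives product densities $u_0,\dots,u_m$ on $X^{I_\Delta}$.

Suppose that $u_{l+1}$ is obtained from $u_l$ by changing the $i$th factor from $b$ to $b'$. Let $w_l$ be the product with $i$th factor $b'-b$ and with every other factor equal to $b$. Then $u_{l+1}-u_l-w_l$ is balanced. For an edge $e=(v,w)$ leaving $\Delta$, its marginal on $e$ is zero if $i\notin I_e$. Otherwise that marginal is supported in $U^{I_e}$, for a $d_v$-ball $U$ of radius $\delta/C_1$.

By \eqref{stokes} and Lemma \ref{filling}, there is a simple balanced chain $h$ of width at most $\delta$ such that
\[
g_y=[\Delta,u_m]-[\Delta,u_0]-\sum_l[\Delta,w_l]-h
\]
is a cycle. It is simple and balanced. For small $\eta$, every term except the first has width at most $\delta$. The first term is non-negative, has width $O(\delta)$, and is bounded below by a positive constant near $y$. By compactness, a positive linear combination of finitely many of the $g_y$ has the required properties.
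\end{proof}

\begin{prop}\label{simple}
There are non-negative simple normalized cycles of arbitrarily small width.
\end{prop}

\begin{proof}
Take $f$ and $g$ from Lemmas \ref{continuous} and \ref{absorber}, and an approximation $f'$ to $f$ from Lemma \ref{approx}. Consider $f'+\|f'-f\|_\infty\,g$. At points of diameter greater than $\delta$ it is non-negative, by the choice of $g$. On the compact set of points of diameter at most $\delta$, the function $f$ is bounded away from zero. So the sum is positive there once $f'$ is close enough to $f$.
\end{proof}

\subsection{Finite covers}

The next lemma is a form of Bowen's construction \cite{Bowen}.

\begin{lemma}\label{bowen}
Let $\calp$ be a finite measurable partition of $X$, and let $\mathcal B$ be a ball about $1$ in the free group $A$. There are a finite right $A$-set $\Omega$ with an invariant probability measure, and a map $c\co\Omega\to\calp$, such that $(c(\omega a))_{a\in\mathcal B}$ has the same law as the list of cells containing $(y\cdot a)_{a\in\mathcal B}$ for uniform $y\in X$.
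\end{lemma}

\begin{proof}
The law in question is a non-negative weighting of the functions $p\co\mathcal B\to\calp$. For each basis element $s$ of $A$, the functions $a\mapsto p(a)$ and $a\mapsto p(sa)$ on $\mathcal B\cap s^{-1}\mathcal B$ are equally distributed. These conditions define a rational polyhedral cone, so the law is a positive real combination of integer points of that cone.

An integer point is a finite set of elements $\omega$, each labeled by a function $p_\omega$. The conditions let us choose permutations $\omega\mapsto\omega s$ such that $p_{\omega s}(a)=p_\omega(sa)$ whenever both sides are defined. Setting $c(\omega)=p_\omega(1)$ gives $c(\omega a)=p_\omega(a)$ for $a\in\mathcal B$, by induction on word length. Take the weighted disjoint union of these $A$-sets.
\end{proof}

\begin{prop}\label{periodic}
For every $\epsilon>0$ there are a non-empty finite right $K$-set $\Theta$ and a map $\psi\co\Theta\to X$ such that $\mathrm{dist}(\psi(\theta s),\psi(\theta)\cdot s)<\epsilon$ for all $\theta\in\Theta$, whenever $s$ is $t$ or a basis element of $H$.
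\end{prop}

\begin{proof}
Take a cycle $f$ of very small width from Proposition \ref{simple}, and representatives $k_i$ for the cosets $i\in J$. Choose a partition $\calp$ of very small mesh such that $f$ depends only on the cells containing the points $x(k_i)$. Consider the finite set consisting of $1$, $t^{-1}$, the $k_i$, and the elements $s$ and $sk_i$ for $s$ in the basis of $H$. Apply Lemma \ref{bowen} with $\mathcal B$ so large that any two members of this set in the same coset of $A$ differ by an element of $\mathcal B$.

Define $\Omega$-valued fields as before, with the product measure. The joint law of the cells that occur at the members of our finite set is then the same for $\Omega$-valued fields as for $X$-valued ones.

A \emph{pattern} is the restriction of an $\Omega$-valued field to the cosets in $J$. Weight each pattern by its measure multiplied by the value of $f$ on its cells. Since $f$ is a cycle, a pattern $x$ and its translate $sx$ have equally distributed restrictions to $J\cap sJ$. Since $f$ is normalized, $x(1)$ and $x(t^{-1})$ are equally distributed. These are homogeneous linear equations in the weights, with integer coefficients. So they have a non-negative integer solution with the same support.

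This solution is a finite set $\Theta_0$ of elements $\theta$ labeled by patterns $x_\theta$. For each basis element $s$, choose a permutation $\theta\mapsto\theta s$ such that $x_{\theta s}(k)=x_\theta(sk)$ whenever both sides are defined. This makes $\Theta_0$ an $H$-set. Put $\pi(\theta)=x_\theta(1)$ and $\pi'(\theta)=x_\theta(t^{-1})$. Following paths in the subtrees $\calt_A$ and $\calt_{t^{-1}A}$, we find that
\[
\pi(\theta a)=\pi(\theta)a,\qquad\pi'(\theta\phi(a))=\pi'(\theta)a\qquad(a\in A).
\]
Moreover, the fibers of $\pi$ and $\pi'$ over any point of $\Omega$ have the same size.

We now use the malnormal special quotient theorem \cite{Wise, AGM}, together with \cite{Osin}. Applied to the malnormal pair $\{A,B\}$ in $H$, it provides finite-index subgroups of $A$ and $B$ with the following property. If $A'\lhd A$ and $B'\lhd B$ have finite index and lie in these subgroups, then $H/\langle\!\langle A',B'\rangle\!\rangle$ is residually finite, and $A/A'$ and $B/B'$ embed in it. Choose $A'$ so that this applies with $B'=\phi(A')$, and so that $A'$ and $B'$ act trivially on $\Theta_0$. We obtain a finite-index subgroup $H'\lhd H$ that acts trivially on $\Theta_0$ and satisfies $H'\cap A=A'$ and $H'\cap B=\phi(A')$.

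Let $\Theta=\Theta_0\times H/H'$, and pull $\pi$ and $\pi'$ back to it. The group $A/A'$ acts freely on $\Theta$ in two ways, directly and through $\phi$. The maps $\pi$ and $\pi'$ are equivariant for the respective actions, and their fibers have equal sizes. Over a point $\omega$ in their common image, the two fibers are thus free sets of equal size for the stabilizer of $\omega$ in $A/A'$. So there is a permutation $\theta\mapsto\theta t$ of $\Theta$ such that
\[
(\theta a)t=(\theta t)\phi(a),\qquad\pi'(\theta t)=\pi(\theta).
\]
This makes $\Theta$ a $K$-set.

Let $\psi(\theta)$ be any point of the cell $c(\pi(\theta))$. Each pattern in use has the same cells at $1$, $t^{-1}$ and the basis elements $s$ as some $X$-valued field whose diameter on $J$ is at most the width of $f$. For that field, the points $x(1)$, $x(s)\cdot s^{-1}$ and $x(t^{-1})\cdot t$ are close together. Since $\pi(\theta s)=x_\theta(s)$ and $\pi(\theta)=x_{\theta t}(t^{-1})$, the inequalities follow once the width and the mesh are small enough.
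\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
Take $\beta$ very close to $\beta_0$, and then apply Proposition \ref{periodic} with a very small constant. Let $\bar\psi\co\Theta\to\Lambda\backslash G$ be the second coordinate of $\psi$. For each generator $s$ of $K$ we can write $\bar\psi(\theta s)=\bar\psi(\theta)\gamma(\theta,s)$, where $\gamma(\theta,s)\in G$ is uniformly as close to $s$ as we like.

The product of these elements along a defining relator of $K$ is close to the identity and fixes a point of $\Lambda\backslash G$. Since $\Lambda$ is discrete and cocompact, this product is trivial. So $\gamma$ extends to a cocycle $\Theta\times K\to G$.

Fix $\theta_0\in\Theta$, with stabilizer $K_0$, and write $\bar\psi(\theta_0)=\Lambda u_0$. Set $u(k)=u_0\gamma(\theta_0,k)$. Then $\rho(k_0)=u(k_0)u_0^{-1}$ defines a homomorphism $\rho\co K_0\to\Lambda$, and $u(k_0k)=\rho(k_0)u(k)$ for all $k_0\in K_0$ and $k\in K$.

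Regard $\widetilde N$ as a subset of the hyperboloid in $\R^{3,1}$, and choose a smooth, compactly supported $\chi\geq0$ on $\widetilde N$ whose $K$-translates sum to $1$. Let $\cald(p)$ be the radial projection to the hyperboloid of
\[
\sum_{k\in K}\chi(k^{-1}p)\,u(k)k^{-1}p.
\]
The map $\cald\co\widetilde N\to\Hy^3$ is $\rho$-equivariant. For $k'\in K$, the point $u(k')^{-1}\cald(k'p)$ is given by the same formula with $\gamma(\theta_0k',k)$ in place of $u(k)$. For $p$ in a compact fundamental domain, only a fixed finite set of $k$ contributes, and for these $\gamma(\theta_0k',k)k^{-1}$ is uniformly close to the identity.

So on each translate of the fundamental domain, $\cald$ is uniformly $C^3$-close to an isometry. The pullback of the hyperbolic metric under $\cald$ descends to the required metric on $\widetilde N/K_0$.
\end{proof}

\end{document}
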